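\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\sS}{\mathsf S}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\ord}{ord}
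\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\en}{en}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\clip}{clip}

\title{Polylogarithmic Hardness of Coloring 3-Colorable Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Coloring a 3-colorable graph with any constant number of colors was recently shown to be \textsf{NP}-hard. Those reductions grow so quickly with the number of colors that the resulting lower bound, as a function of the number $n$ of vertices, is an iterated logarithm. The best polynomial time algorithms use $n^{\Omega(1)}$ colors.

We prove that, for an absolute constant $c>0$, no polynomial time algorithm colors 3-colorable graphs with $(\log n)^c$ colors, unless \textsf{NP} has quasi-polynomial time algorithms. The same holds for graphs that map to any fixed odd cycle, and for the graphs close to a tensor $K_3\times G$ studied by Brakensiek and Davies. We reduce directly from Label Cover, and the blow-up for $Q$ colors is $N^{\operatorname{poly}(Q)}$. The proof combines a Borsuk--Ulam theorem for products of 3-spheres with a circle-valued short code built from Reed--Solomon codes.
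\end{abstract}

\section{Introduction}

Given a 3-colorable graph on $n$ vertices, how many colors does an efficient algorithm need? On the algorithmic side, a line of work starting with Wigderson~\cite{Wig} and with Karger, Motwani, and Sudan~\cite{KMS} has reached $O(n^{0.1537})$ colors~\cite{DKYY}. On the hardness side, until this year it was open whether six colors suffice. Then Fei, Minzer, and Wang~\cite{FMW} proved that every constant number of colors is \textsf{NP}-hard to achieve, and OpenAI~\cite{OAI} gave a different proof with a stronger conclusion.

These results say little about how the number of colors must grow with $n$. Fei, Minzer, and Wang remark that, with superpolynomial reductions, their method rules out $\log\log\cdots\log n$ colors, with perhaps as many as ten logarithms. Polylogarithmic lower bounds are known for hypergraphs. For graphs of constant chromatic number they were known only under strengthened forms of the 2-to-1 conjecture~\cite{DS}.

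Our starting point is the work of Brakensiek and Davies~\cite{BD}. To understand what makes 3-colorable graphs hard to color, they studied graphs close to a tensor $K_3\times G$. They showed that such graphs are \textsf{NP}-hard to 3-color, and asked for hardness with more colors. For their graphs, and for 3-colorable graphs in general, we consider the following question.

\bigskip
{\centering\emph{Under a standard assumption, does an efficient algorithm need $(\log n)^{\Omega(1)}$ colors?}\par}
\bigskip

We show that it does.

\subsection{Problem and theorem statements}

Write $\mathsf{QP}=\mathsf{DTIME}(2^{\operatorname{polylog} n})$. Logarithms are base 2.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, unless $\mathsf{NP}\subseteq\mathsf{QP}$, no quasi-polynomial time algorithm colors all sufficiently large 3-colorable $n$-vertex graphs with $(\log n)^c$ colors.
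\end{theorem}

Theorem~\ref{thm:main} comes from a reduction whose exponent is polynomial in the number of colors. Let $C_L$ be the cycle of length $L$, so that a homomorphism to $C_3$ is a 3-coloring.

\begin{theorem}\label{thm:reduction}
There is an absolute constant $C$ with the following property. For every odd $L\ge3$, there is a deterministic algorithm that takes a 3-CNF formula of size $N\ge 2$ and an integer $Q\ge Q_0(L)$, runs in time $N^{Q^C}$, and outputs a simple graph $H$ such that
\begin{itemize}
\item[(a)] if the formula is satisfiable, then $H$ has a homomorphism to $C_L$;
\item[(b)] if the formula is unsatisfiable, then $H$ is not $Q$-colorable.
\end{itemize}
\end{theorem}

We record two more consequences. Following~\cite{BD}, a graph is \emph{$\eps$-near} $K_3\times G$ if it arises from that tensor product by deleting at most an $\eps$ fraction of the edges at each vertex.

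\begin{corollary}\label{cor:eth}
Under the Exponential Time Hypothesis, for every large constant $Q$, no algorithm $Q$-colors 3-colorable graphs in time $\exp(O(n^{1/Q^{C+1}}))$.
\end{corollary}

\begin{corollary}\label{cor:tensor}
For every fixed $\eps>0$, Theorem~\ref{thm:main} holds, with $c/2$ in place of $c$, for inputs that are $\eps$-near $K_3\times G$ for some $G$.
\end{corollary}

Our constant $c$ is very small, and we make no attempt to optimize it.

\subsection{Related work}

\paragraph{Approximate coloring algorithms}
Bansal, Huang, and Lee~\cite{BHL} recently renewed progress on SDP rounding. The bound $O(n^{0.1537})$ is due to Deguchi, Kawarabayashi, Yoneda, and Yoneda~\cite{DKYY}. Graphs that are $\eps$-near $K_3\times G$ can be 3-colored in polynomial time when $\eps$ is small and $G$ is a mild expander~\cite{BD}.

\paragraph{Hardness of approximate graph coloring}
For 3-colorable graphs, hardness was known for four colors~\cite{KLS} and then five~\cite{BBKO}. The constant-color theorem of~\cite{FMW} proves the 4-to-1 conjecture and applies the reductions of~\cite{DMR,KOWZ,GS}. The proof in~\cite{OAI} uses long codes over the circle, Austin's junta theorem~\cite{Austin}, and a Ramsey argument. It also excludes linear-size independent sets, which our proof does not. Our graph is defined as in~\cite{OAI}: phase vectors are linked into a metric space, and a point is adjacent to the points near its half-shift. The choice of phase vectors and the soundness analysis are different. The odd-cycle promise comes from~\cite{BG}, and the use of topology in this area from~\cite{Lov,KOWZ}.

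\paragraph{Hypergraphs and short codes}
For 2-colorable hypergraphs, it is quasi-\textsf{NP}-hard to use $(\log n)^{1/8}$ colors in uniformity 3~\cite{BKR} and $2^{(\log n)^{\Omega(1)}}$ colors in uniformity 12~\cite{KS}. The usual way to shrink a long code is the low-degree code~\cite{BGHMRS,DHSV}. For $T$-bit labels, it gives $k$-wise independence with descriptions of length $T^{\Theta(\log k)}$. We need $k=\operatorname{poly}(T)$ with length $\operatorname{poly}(T)$.

\paragraph{Reconstruction from power sums}
Lemma~\ref{lem:reconstruct} is a form of Prony's method. The idea of recovering algebraic functions from the power sums of sparse Reed--Solomon tables, and then reading off an assignment using valuations, comes from OpenAI's hardness proof for the closest vector problem~\cite{CVP}. We prove the version that we need.

\subsection{Technical overview}

\paragraph{The topological obstruction}
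First suppose that we could afford long codes. A vertex consists of $r=O(Q)$ Label Cover questions, together with a table for each one that assigns a phase in $\R/\Z$ to every label. A satisfying labeling selects one phase per table, and their sum determines the color. Conversely, a $Q$-coloring gives a Lipschitz map to the unit sphere of $\CC^r$ that rotates whenever one whole table is rotated.

Pick $r$ constraints $(x_i,y_i)$. As $t_i$ goes from $0$ to $1$, deform a random table for $y_i$ into a random table for $x_i$. When $t_i=0$, a junta theorem says that only a list $J_i$ of labels matters. Thus rotating only the labels in $J_i$ has the same effect as rotating the whole table. When $t_i=1$, rotating these labels has no effect, since otherwise we could decode a good labeling. A cylinder with these two boundary conditions describes the Hopf bundle $S^3\to S^2$. So we obtain an equivariant map from $(S^3)^r$ to $\CC^r\setminus\{0\}$, and no such map exists.

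\paragraph{The short code}
The argument takes a union bound over $2^{\operatorname{poly}(r)}$ parameter values. It therefore needs exponentially small failure probabilities, and labels of $\operatorname{poly}(r)$ bits. Long codes would then be doubly exponential in $r$. Instead, we encode a label $a$ as a polynomial $P_a$ over a field $\F_p$ of size $\operatorname{poly}(r)$, and allow only the phase vectors $a\mapsto\sum_s z(s,P_a(s))$.

\paragraph{Recovering a long code}
The rotation of a list $J_i$ is not available in the short code, so we recover it in the analysis. Each low-energy Fourier character corresponds to a short integer combination of algebraic functions, which we call \emph{atoms}. Assigning phases to the atoms defines a Fourier multiplier, which we call a \emph{twist}. The key fact is that twists preserve products of Gaussian-smoothed functions up to exponentially small error (Lemma~\ref{lem:twist}). Hence they behave like translations, and they lift our sphere-valued map to a long code over the atoms. We only control the Lipschitz constant of the lift along Reed--Solomon hash functions, but this suffices for a junta theorem with exponentially small failure probability (Lemma~\ref{lem:junta}).

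\subsection{Paper outline}
Section~\ref{sec:prelim} fixes parameters and collects tools. Section~\ref{sec:hardness} gives the reduction and deduces the main results from its soundness. Section~\ref{sec:code} analyzes the short code, and Section~\ref{sec:sound} proves soundness. Section~\ref{sec:conclusion} lists open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Important definitions and parameters}

Let $\T=\R/\Z$ and $\ee(\theta)=\exp(2\pi\mathrm i\theta)$. Tori carry the uniform probability measure. Norms of functions are taken with respect to probability measures, and norms of integer vectors with respect to counting measure. We write $|\cdot|$ for Euclidean length, and $\clip$ for truncation of each real coordinate to $[-2,2]$.

Fix the odd integer $L$ and let $\gamma=1/(2L)$. A 1-Lipschitz function $f:\T\to\R$ with $\max f-\min f\ge\gamma/2$ has variance $\Omega(\gamma^3)$, and it satisfies $\sum_j j^2|\hat f(j)|^2\le1$. So there are $j_*$ and $c_*>0$, depending only on $\gamma$, such that every such $f$ has
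\begin{equation}\label{eq:jstar}
\textstyle\sum_{j=1}^{j_*}|\hat f(j)|^2\ge c_*^2 .
\end{equation}
We set $r=Qj_*$ and
\begin{gather*}
\eta=r^{-3},\qquad \sigma=r^{-20},\qquad \tau=2^{-r^{130}},\qquad m=r^{160},\qquad T=r^{200},\\
A_0=T^2,\qquad A=T^3,\qquad B=A^{20},\qquad D=B^{C_0},
\end{gather*}
where $C_0$ is a large absolute constant. Let $p$ be a prime in $[D^4,2D^4]$. The exponents hidden in bounds of the form $B^{O(1)}$ do not depend on $C_0$. Throughout, $Q$ is sufficiently large in terms of $L$. Note that $p=r^{O(1)}$.

A number is \emph{negligible} if it is at most $2^{-\Omega(A^2)}$. Such numbers stay negligible after multiplication by $2^{O(A)}$. We write $f\approx g$ if $\|f-g\|_2$ is negligible, and $f\preceq b$ if $\max(f-b,0)\approx0$.

\subsection{Standard tools}

\paragraph{Label Cover}
Let $\Sigma=\{1,\dots,7\}$. We apply parallel repetition~\cite{Raz} to the clause--variable game given by the PCP theorem~\cite{AS,ALMSS}.

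\begin{theorem}\label{thm:lc}
From a 3-CNF formula of size $N$, one can construct in time $N^{O(T)}$ a bipartite multigraph with the following data. Left vertices $x$ have labels in $\Sigma^T$, and right vertices $y$ have labels in $\{0,1\}^T$. Each edge $e=(x,y)$ has a map $\pi_e:\Sigma^T\to\{0,1\}^T$ that acts coordinatewise, by maps $\pi_{e,j}:\Sigma\to\{0,1\}$. If the formula is satisfiable, some labeling $\psi$ has $\pi_e(\psi(x))=\psi(y)$ on every edge. Otherwise, every labeling satisfies at most a $2^{-\Omega(T)}$ fraction of the edges.
\end{theorem}

\paragraph{Hypercontractivity}
On a torus $\T^I$, let $\sP_\rho$ multiply the Fourier coefficient at $\nu\in\Z^I$ by $\rho^{\|\nu\|_1}$. Weissler's theorem for the circle~\cite{Wei}, which tensorizes, gives
\begin{equation}\label{eq:hyper}
\|\sP_\rho f\|_{b}\le\|f\|_{a}\qquad\text{for } 1<a\le b<\infty \text{ and } \rho^2\le\tfrac{a-1}{b-1}.
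\end{equation}

\paragraph{Heights}
Let $\K=\F_p(X)$ and fix an algebraic closure $\overline\K$. By a \emph{valuation} we mean an extension to $\overline\K$ of either $-\deg$ or the order of vanishing at an irreducible polynomial. For each $s\in\F_p$, fix one valuation $\ord_s$ above $X-s$. If $\ord_s\alpha\ge0$, write $\alpha(s)\in\overline\F_p$ for the residue of $\alpha$.

The height $\hgt(\alpha)$ is the degree over $\F_p$ of the pole divisor of $\alpha$ in $\K(\alpha)$, divided by $[\K(\alpha):\K]$. We use the following facts (see~\cite[Chapters 1 and 3]{Sti}). The heights of $\alpha+\beta$ and $\alpha\beta$ are at most $\hgt(\alpha)+\hgt(\beta)$, and $\hgt(1/\alpha)=\hgt(\alpha)$. A root of a nonzero polynomial in $\F_p[X][Y]$ has height at most the $X$-degree of that polynomial. If $\alpha\neq0$ has degree at most $b$ over $\K$, then
\begin{equation}\label{eq:liouville}
|\ord\alpha|\le b\hgt(\alpha)\ \text{ for every valuation,}\qquad |\{s:\ord_s\alpha>0\}|\le b\hgt(\alpha).
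\end{equation}

\subsection{A topological proposition}

Fix positive integers $j_1,\dots,j_r\le j_*$, and let $R_\theta=\operatorname{diag}(\ee(j_1\theta),\dots,\ee(j_r\theta))$ act on $\CC^r$. Let $\mathbb G$ be the set of points $(t,\phi)\in[0,1]^r\times\T^r$ whose coordinates are multiples of $p^{-2}$. Two points of $\mathbb G$ are \emph{neighbors} if they differ by one step in one coordinate.

\begin{proposition}\label{prop:topology}
No map $\Theta:\mathbb G\to\CC^r$ satisfies all of the following, where $\theta$ ranges over the multiples of $p^{-2}$.
\begin{itemize}
\item[(i)] $1/2\le|\Theta|\le2$ at every point.
\item[(ii)] The values of $\Theta$ at neighbors differ by at most $r^{-2}$.
\item[(iii)] $|\Theta(t,\phi+\theta\one_i)-R_\theta\Theta(t,\phi)|\le r^{-2}$ whenever $t_i=0$.
\item[(iv)] $|\Theta(t,\phi+\theta\one_i)-\Theta(t,\phi)|\le r^{-2}$ whenever $t_i=1$.
\end{itemize}
\end{proposition}

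\begin{proof}
Extend $\Theta$ multilinearly on each cell. The extension has $|\Theta|\ge1/2-2/r$. It satisfies (iii) and (iv) at all points of the faces, and for all $\theta\in\T$, with error $3r^{-2}$.

We first remove this error. Define
\[
M_i^0\Theta=\int R_{-\theta}\Theta(t,\phi+\theta\one_i)\,d\theta,\qquad M_i^1\Theta=\int\Theta(t,\phi+\theta\one_i)\,d\theta .
\]
Take continuous $h_0,h_1:[0,1]\to[0,1]$ with $h_b(b)=1$ and $h_b$ supported very close to $b$. Put $M_i=I+\sum_{b}h_b(t_i)(M_i^b-I)$. The operators $M_i$ commute and are contractions in the supremum norm. If the supports are small enough, then $\|M_i\Theta-\Theta\|_\infty\le4r^{-2}$. Hence $\Theta'=M_1\cdots M_r\Theta$ is within $4/r$ of $\Theta$. It never vanishes, and it satisfies (iii) and (iv) exactly.

Write a point of the $i$th factor of $(S^3)^r$ as $(\cos(\pi t_i/2)\ee(a_i),\sin(\pi t_i/2)\ee(b_i))$. By the exact boundary conditions, $R_{b_1+\dots+b_r}\Theta'(t,a-b)$ is a well-defined continuous function on $(S^3)^r$. Rotating any one factor by $\theta$ multiplies it by $R_\theta$. It is therefore a nowhere zero section of the rank $r$ bundle $\bigoplus_l\mathcal O(j_l,\dots,j_l)$ over $(\mathbb{CP}^1)^r$. Such a section forces the top Chern class to vanish~\cite{MS}. But, with $x_i$ generating the second cohomology of the $i$th factor, this class is $\prod_l j_l(x_1+\dots+x_r)=r!\,(\prod_lj_l)\,x_1\cdots x_r\ne0$.
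\end{proof}

\section{Hardness}\label{sec:hardness}

\subsection{The reduction}

Take the instance of Theorem~\ref{thm:lc}. For a label $a$ of either side, let $P_a\in\F_p[X]$ be the polynomial of degree less than $T$ with $P_a(j)=a_j$ for $j\in[T]$.

A \emph{site} is a vertex or an edge of the instance. The labels of an edge $e=(x,y)$ are those of $x$. A \emph{table} for a vertex is a map $z:\F_p\times\F_p\to\T$, and a table for an edge is a map $z:\F_p\times\F_p^2\to\T$. We call $z(s,\cdot)$ the \emph{row} $s$. In the two cases, the \emph{phase function} of $z$ is
\[
z[a]=\sum_{s\in\F_p}z\big(s,P_a(s)\big)\qquad\text{and}\qquad z[a]=\sum_{s\in\F_p}z\big(s,(P_a(s),P_{\pi_e(a)}(s))\big).
\]
A table for an endpoint of $e$ can be viewed as a table for $e$, by ignoring one coordinate.

A \emph{point} $u=(\vec q,\vec z)$ consists of $r$ sites $q_i$ and a table $z_i$ for each. Its phase function is $(a_1,\dots,a_r)\mapsto\sum_iz_i[a_i]$. Let $u+\theta$ be obtained by adding $\theta$ to every entry in row $0$ of $z_1$. This adds $\theta$ to the phase function. A point is a \emph{grid point} if all its entries are multiples of $1/(2p^2)$.

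Write $\vec q\,'\le\vec q$ if each $q_i'$ equals $q_i$ or is an endpoint of $q_i$. In this case, phase functions at $\vec q\,'$ pull back to functions on the labels of $\vec q$. For points $u$ at $\vec q$ and $u'$ at $\vec q\,'$, let $\|u-u'\|$ be the largest distance in $\T$ between their phase functions, over the labels of $\vec q$. Join each such pair of grid points by an undirected link of length $\|u-u'\|$, and let $\dist$ be the shortest path distance.

The vertices of $H$ are the grid points, and
\[
\{u,u'\}\in E(H)\quad\text{if and only if}\quad\dist(u+\tfrac12,u')\le\gamma .
\]
This relation is symmetric, since $u\mapsto u+\frac12$ is an involution that preserves link lengths. If it has a loop, we output $K_{Q+1}$ instead.

\begin{lemma}[Completeness]\label{lem:complete}
If the formula is satisfiable, then $H$ has a homomorphism to $C_L$.
\end{lemma}

\begin{lemma}[Soundness]\label{lem:sound}
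If the formula is unsatisfiable, then $H$ is not $Q$-colorable.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
There are at most $N^{O(rT)}(2p^2)^{rp^3}$ grid points, and a tuple of sites has at most $7^{rT}$ labels. Since $r\le Q^2$, all links and distances can be computed in time $N^{Q^C}$. Now apply the two lemmas.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:eth}]
Take $L=3$ and $Q=\lceil\log N\rceil$. Pad $H$ with isolated vertices to $n=2^{Q^{C+1}}$ vertices. With $c=1/(C+1)$ we have $(\log n)^c=Q$. Running a coloring algorithm on $H$ and checking its output then decides satisfiability in quasi-polynomial time. For the corollary, keep $Q$ fixed. Since $n\le N^{Q^C}$, we would decide satisfiability in time $\exp(O(N^{1/Q}))$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tensor}]
Let $H$ be a 3-colorable graph on $n$ vertices. Form $G$ by attaching $\lceil n/\eps\rceil$ leaves to each vertex, and let $G_0$ be the star forest formed by the new edges. Identify $V(K_3)$ with $\Z_3$. Let $H'$ be $K_3\times G_0$ together with a copy of $H$ on $\{0\}\times V(H)$.

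Extend a 3-coloring $\psi$ of $H$ to be constant on each star. The map $(a,v)\mapsto(a+\psi(v),v)$ takes $H'$ to a subgraph of $K_3\times G$ that contains $K_3\times G_0$. Leaves lose no edges. Every other vertex loses at most $2n$ out of at least $2n/\eps$ edges. Thus $H'$ is $\eps$-near $K_3\times G$. It has $O(n^2/\eps)$ vertices, and any coloring of it gives a coloring of $H$.
\end{proof}

\subsection{Completeness: Proof of Lemma~\ref{lem:complete}}

Evaluate the phase function of each grid point $u$ at a satisfying labeling, obtaining $h(u)\in\T$. Then $h$ is 1-Lipschitz along every link, and $h(u+\frac12)=h(u)+\frac12$. So adjacent $u,u'$ satisfy $Lh(u)-Lh(u')\in[\frac{L-1}2,\frac{L+1}2]$ modulo $L$. In particular, there are no loops. The map $u\mapsto\lfloor Lh(u)\rfloor$ sends edges to pairs in $\Z_L$ with difference $\pm\frac{L-1}2$, and these pairs form a cycle of length $L$.\qed

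\section{Properties of the Short Code}\label{sec:code}

\subsection{Atoms}

\begin{definition}
An \emph{atom} is an element of $\overline\K$ that is integral over $\F_p[X]$ and is a root of a nonzero polynomial in $\F_p[X][Y]$ with degree at most $B^4$ in each variable. The finite set of atoms is denoted $\cA$.
\end{definition}

By \eqref{eq:liouville}, distinct atoms $\alpha,\alpha'$ satisfy
\begin{equation}\label{eq:collide}
|\{s\in\F_p:\alpha(s)=\alpha'(s)\}|\le2B^{12}.
\end{equation}

The next lemma concerns an arbitrary integer combination of codewords. If the combination looks sparse at a typical evaluation point, then it has the same low-order moments as a sparse combination of atoms.

\begin{lemma}[Reconstruction Lemma]\label{lem:reconstruct}
Let $(\xi_a)$ be a finite family of pairs of polynomials in $\F_p[X]$ of degree less than $T$, and let $n_a\in\Z$. For $s\in\F_p$ and $w\in\F_p^2$, put $\chi_s(w)=\sum_{a:\xi_a(s)=w}n_a$. Suppose that $b:=2\,\E_s\|\chi_s\|_2^2\le B$. Then there is $\nu:\cA^2\to\Z$ with $\|\nu\|_1\le b$ such that
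\begin{itemize}
\item[(a)] $\sum_\xi\nu(\xi)f(\xi)=\sum_an_af(\xi_a)$ for every $f\in\overline\K[Y_1,Y_2]$ of degree at most $D$;
\item[(b)] $\ord f(\xi)\ge\min_a\ord f(\xi_a)$ for every $\xi\in\supp\nu$, every valuation, and every $f\in\K[Y_1,Y_2]$ of degree at most $7$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\mu(f)=\sum_an_af(\xi_a)$. For a monomial $f$, the polynomial $\mu(f)$ has degree at most $T\deg f$, and its value at $s$ is $\sum_w\chi_s(w)f(w)$. Integer vectors satisfy $\|\cdot\|_1\le\|\cdot\|_2^2$, so $S=\{s:\|\chi_s\|_1\le b\}$ has at least $p/2$ elements. For $s\in S$, the nonzero entries of $\chi_s$ are nonzero modulo $p$. If $\chi_s=0$ for all $s\in S$, then $\mu$ vanishes in degree at most $D$, and we take $\nu=0$. Assume otherwise.

\emph{The support.} Fix $l\in\{1,2\}$. Let $\rho\le B$ be the largest number of distinct $l$th coordinates in $\supp\chi_s$ for $s\in S$, attained at $s_0$. Consider the matrix $(\mu(fY_l^j))$, with rows indexed by monomials $f$ of degree at most $B$ and columns by $0\le j\le\rho$. These monomials span all functions on any $B$ points. So, at $s\in S$, the kernel of the matrix consists exactly of the polynomials in $Y_l$ of degree at most $\rho$ that vanish on $\supp\chi_s$. The rank is thus at most $\rho$ on $S$, and the first $\rho$ columns are independent at $s_0$.

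All minors have degree less than $p/2$, so the rank over $\K$ is $\rho$. Cramer's rule gives a kernel element $g_l\in\F_p[X][Y_l]$ with degree $\rho$ in $Y_l$ and at most $2B^2T$ in $X$, whose leading coefficient is nonzero at $s_0$. For every $s\in S$, the specialization $g_l(s,\cdot)$ vanishes on $\supp\chi_s$. At $s_0$ it has $\rho$ distinct roots, so $g_l$ has nonzero discriminant.

For a monomial $f$ of degree at most $D$, the polynomial $\mu(fg_l)$ vanishes on $S$ and has degree less than $p/2$. It is therefore zero. Let $\Xi$ be the set of pairs consisting of a root of $g_1$ and a root of $g_2$. For $\xi\in\Xi$, let $\ell_\xi$ be the product of univariate Lagrange polynomials that is $1$ at $\xi$ and $0$ on the rest of $\Xi$. Division by $g_1$ and $g_2$ gives
\begin{equation}\label{eq:prony}
\mu(f)=\sum_{\xi\in\Xi}c_\xi f(\xi)\quad\text{for }\deg f\le D,\qquad\text{where }c_\xi=\mu(\ell_\xi).
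\end{equation}
The field $\K(\xi)$ has degree at most $B^2$ over $\K$. It contains $c_\xi$ and every $\ell_\xi(\xi_a)$. Expanding $\ell_\xi$ in monomials shows that these elements have height $B^{O(1)}$.

\emph{The weights.} Discard from $S$ the $B^{O(1)}$ zeros of the leading coefficients and discriminants of $g_1$ and $g_2$. At least $p/3$ values $s$ remain. At each of them, $\Xi$ reduces injectively onto a set containing $\supp\chi_s$. Hence $c_\xi(s)=\chi_s(\xi(s))$ modulo $p$, where $\chi_s$ is zero outside $\F_p^2$. In particular, $c_\xi$ has the same residue in $[-B,B]$ for at least $p/(9B)$ values of $s$. By \eqref{eq:liouville}, $c_\xi$ equals that integer, which we call $\nu(\xi)$. At any remaining $s$ we now have $\nu(\xi)=\chi_s(\xi(s))$ for all $\xi$, so $\|\nu\|_1\le b$. This proves (a).

\emph{The valuations.} Let $\xi$ and $f$ be as in (b), and let $j=\lfloor D/10\rfloor$. By \eqref{eq:prony},
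\[
\nu(\xi)f(\xi)^j=\sum_an_af(\xi_a)^j\ell_\xi(\xi_a).
\]
With \eqref{eq:liouville}, this gives $\ord f(\xi)\ge\min_a\ord f(\xi_a)-B^{O(1)}/j$. The error is less than $B^{-2}$ by the choice of $C_0$. The minimum is an integer or $\infty$, and $\ord f(\xi)$, if finite, has denominator at most $B^2$. This proves (b). Taking $f=Y_l$ shows that the coordinates of $\xi$ are integral, so they are atoms.
\end{proof}

A \emph{frequency} for a table is an integer array $\chi$ of the same shape, with rows $\chi_s$. Its \emph{energy} is $\en(\chi)=\E_s\|\chi_s\|_2^2$. We call $\chi$ \emph{legal} if $\langle\chi,z\rangle=\sum_an_az[a]$ for all $z$, for some integers $n_a$. By duality, a function that depends on a table only through its phase function has only legal frequencies.

\begin{definition}
A vector $\nu\in\Z^\cA$ \emph{represents} a frequency $\chi$ for a vertex table if
\[
\sum_w\chi_s(w)w^j=\sum_\alpha\nu(\alpha)\alpha(s)^j\quad\text{in }\overline\F_p,\qquad\text{for all }s\in\F_p\text{ and }0\le j\le D.
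\]
\end{definition}

Representation is additive in $(\nu,\chi)$.

\begin{proposition}\label{prop:represent}
\leavevmode
\begin{itemize}
\item[(a)] If $\chi$ is legal and $2\en(\chi)\le B$, then some $\nu$ with $\|\nu\|_1\le2\en(\chi)$ represents $\chi$.
\item[(b)] If $\nu$ represents $\chi$ and $\|\nu\|_1+\|\chi_s\|_1\le D$, then $\chi_s$ is the image of $\nu$ under $\alpha\mapsto\alpha(s)$.
\item[(c)] If $\nu$ represents $0$ and $\|\nu\|_1\le D$, then $\nu=0$.
\end{itemize}
\end{proposition}

\begin{proof}
For (a), apply Lemma~\ref{lem:reconstruct} with $\xi_a=(P_a,0)$ and take residues. Part (b) follows from the invertibility of Vandermonde matrices, since $D<p$. For (c), use \eqref{eq:collide} to choose $s$ at which the atoms of $\supp\nu$ have distinct residues, and apply (b).
\end{proof}

Atoms need not be codewords, but they still respect the constraints. Fix an edge $e$. Let $Z=\prod_{j=1}^T(X-j)$. Choose $\tilde\pi\in\F_p[X,Y]$, of degree at most $6$ in $Y$, with $\tilde\pi(j,o)=\pi_{e,j}(o)$ for $j\in[T]$ and $o\in\Sigma$.

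\begin{definition}
An atom $\beta$ is an \emph{$e$-partner} of an atom $\alpha$ if both $\prod_{o\in\Sigma}(\alpha-o)/Z$ and $(\beta-\tilde\pi(X,\alpha))/Z$ are integral over $\F_p[X]$, and $\ord(\beta/Z)>0$ for every valuation extending $-\deg$.
\end{definition}

\begin{proposition}\label{prop:partner}
Let $e=(x,y)$ be an edge.
\begin{itemize}
\item[(a)] An atom $\alpha$ has at most one $e$-partner $\beta$. If it has one, then $(\alpha(j))_{j\in[T]}$ lies in $\Sigma^T$, and $\pi_e$ maps it to $(\beta(j))_{j\in[T]}$.
\item[(b)] Let $\chi^e$ be a legal frequency for $e$ with $2\en(\chi^e)\le B$, and let $\chi^x,\chi^y$ be its restrictions to tables for $x$ and $y$. These are represented by vectors $\nu^x,\nu^y$ of $\ell_1$ norm at most $B$. Every atom of $\supp\nu^x$ has an $e$-partner, and $\nu^y$ is the image of $\nu^x$ under the partner map.
\end{itemize}
\end{proposition}

\begin{proof}
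If $\beta$ and $\beta'$ are both partners of $\alpha$, then $(\beta-\beta')/Z$ has a zero and no poles, so it is $0$. Taking residues at $j\in[T]$ gives the rest of (a). For (b), apply Lemma~\ref{lem:reconstruct} with $\xi_a=(P_a,P_{\pi_e(a)})$. These pairs satisfy the three conditions defining a partner. By part (b) of that lemma, so does every pair in $\supp\nu$. Let $\nu^x$ and $\nu^y$ be the marginals of $\nu$.
\end{proof}

\subsection{Twists}\label{sec:twists}

In this subsection, $\omega$ consists of $r$ independent uniform vertex tables, called \emph{active}, and possibly other independent variables. Fourier expansions are taken in the active tables. For $\chi=(\chi_1,\dots,\chi_r)$, let $\en(\chi)=\sum_i\en(\chi_i)$. A function is \emph{legal} if it depends on each active table only through its phase function.

Let $\sS_b$ be the operator that averages over independent Gaussian noise of variance $1/(bp)$ in each active entry. Its Fourier multiplier is $\exp(-2\pi^2\en(\chi)/b)$. Define
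\[
\cF(b)=\{\sS_bh:\ h\text{ is real and legal, and }|h|\le2^b\}.
\]
These classes increase with $b$, and $\cF(b)+\cF(b)\subseteq\cF(b+1)$. Moreover,
\begin{equation}\label{eq:algebra}
\cF(b)\cdot\cF(b')\subseteq\cF(b+b').
\end{equation}
To see this, let $g,g'$ be independent noises for $\sS_b,\sS_{b'}$. Then $\bar g=(bg+b'g')/(b+b')$ is distributed as the noise for $\sS_{b+b'}$, and it is independent of $(g-\bar g,g'-\bar g)$. So $\sS_bh\cdot\sS_{b'}h'$ is $\sS_{b+b'}$ applied to $\E[h(\omega+g-\bar g)h'(\omega+g'-\bar g)]$.

Suppose that each $\chi_i$ is represented by some $\nu_i$ with $\|\nu_i\|_1\le B$. By Proposition~\ref{prop:represent}(c), $\nu(\chi)=(\nu_1,\dots,\nu_r)$ is unique. We define the \emph{weight} $\wt(\chi)=\|\nu(\chi)\|_1$. All other frequencies have infinite weight.

\begin{definition}
For $v\in(\T^\cA)^r$, the \emph{twist} $U_v$ multiplies the Fourier coefficient at $\chi$ by $\ee(\langle\nu(\chi),v\rangle)$ if $\wt(\chi)<\infty$, and by $0$ otherwise.
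\end{definition}

Twists are contractions on $L^2$. They preserve real functions and legal functions, and $U_vU_{v'}=U_{v+v'}$.

\begin{lemma}[Twist Lemma]\label{lem:twist}
Let $U$ be a twist.
\begin{itemize}
\item[(a)] If $f,g\in\cF(A^3)$, then $\|U(fg)-Uf\cdot Ug\|_1\le2^{-A^6}$.
\item[(b)] If $f\in\cF(A)$ and $k\le A^2$ is a positive integer, then $\Pr[\,|Uf|>\frac32\|f\|_{2k}+2^{-A}\,]\le2^{-k}+2^{-A^2}$.
\item[(c)] If $f\in\cF(A)$ and $|f|\le b$, where $b\ge1/p$, then $|Uf|\preceq2b$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $E=A^3$, and let $\Pi_d$ project onto frequencies of weight at most $d$. For $d\le B$, a legal frequency of weight more than $d$ has energy more than $d/2$, by Proposition~\ref{prop:represent}(a). Thus
\begin{equation}\label{eq:tail}
\|f-\Pi_df\|_2\le2^{E-8d/E}.
\end{equation}
We also claim that, for $d\le B$ and integers $1\le k\le E$,
\begin{equation}\label{eq:moments}
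\|\Pi_df\|_{2k}\le(2k-1)^{d/2}\,2^E.
\end{equation}
Let $\Gamma$ be the finite group of active tables in which every row has the form $w\mapsto h(w)/p$, with $h\in\F_p[Y]$ of degree at most $D$. A frequency is trivial on $\Gamma$ exactly when $0$ represents it. So $\wt(\chi)$ and $\nu(\chi)$ depend only on the restriction of $\chi$ to $\Gamma$, and $\Pi_d$ acts as an orthogonal projection on each coset of $\Gamma$.

Fix a coset, and replace each character $\chi$ in the expansion of $\Pi_df$ on it by the character $\nu(\chi)$ of $(\T^\cA)^r$. By Proposition~\ref{prop:represent}(c), a signed sum of at most $2k$ of the former is trivial exactly when the corresponding sum of the latter is. The replacement therefore preserves the $L^2$ and $L^{2k}$ norms. Now \eqref{eq:hyper} gives \eqref{eq:moments} on each coset.

Take $d=E^6$ and $d'=E^4$. By \eqref{eq:moments}, $\|f-\Pi_df\|_4\le2^{E+d}$. Interpolating with \eqref{eq:tail},
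\[
\|f-\Pi_df\|_{2E/(E-1)}\le\|f-\Pi_df\|_2^{1-2/E}\,\|f-\Pi_df\|_4^{2/E}\le2^{E-d/E}.
\]
H\"older's inequality then gives
\[
\|fg-\Pi_df\cdot\Pi_{d'}g\|_2\le\|f\|_\infty\|g-\Pi_{d'}g\|_2+\|f-\Pi_df\|_{2E/(E-1)}\|\Pi_{d'}g\|_{2E}\le2^{-E^3}.
\]
Since $d+d'\le B$, additivity gives $U(\Pi_df\cdot\Pi_{d'}g)=U\Pi_df\cdot U\Pi_{d'}g$ exactly. By \eqref{eq:tail} and Cauchy--Schwarz, this is within $2^{-E^3}$ of $Uf\cdot Ug$ in $L^1$. Part (a) follows.

(b) By \eqref{eq:algebra}, $f^j\in\cF(A^3)$ for $j\le k$. By (a) and Markov's inequality, outside an event of probability $2^{-A^2}$ we have
\[
|Uf|\le2^{A^2}\qquad\text{and}\qquad|U(f^j)-Uf\cdot U(f^{j-1})|\le2^{-A^5}\quad(2\le j\le k).
\]
There, $|U(f^k)-(Uf)^k|\le k2^{A^4-A^5}\le2^{-Ak}$, so $|Uf|\le|U(f^k)|^{1/k}+2^{-A}$. Now apply Markov's inequality using $\|U(f^k)\|_2\le\|f\|_{2k}^k$.

(c) By (b) with $k=A^2$, the event $|Uf|>2b$ has probability at most $2^{1-A^2}$. By (a), the integral of $(Uf)^2$ over this event is at most $2^{-A^6}+\|U(f^2)\|_2\,2^{(1-A^2)/2}$, which is negligible.
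\end{proof}

\section{Soundness: Proof of Lemma~\ref{lem:sound}}\label{sec:sound}

Suppose that the formula is unsatisfiable and that $H$ has a proper coloring with classes $I_1,\dots,I_Q$. Then $H$ is the graph on grid points, and it has no loops. We will construct a map that contradicts Proposition~\ref{prop:topology}.

\subsection{From a coloring to a map into a sphere}

\begin{proposition}\label{prop:sphere}
For suitable $j_1,\dots,j_r\in[j_*]$, there is a map $F$ from all points to the unit sphere of $\CC^r$ such that $F(u+\theta)=R_\theta F(u)$. It satisfies $|F(u)-F(u')|\le r\|u-u'\|$ if $u,u'$ have the same sites, and $|F(u)-F(u')|\le r\|u-u'\|+4r^2/p$ if their sites are comparable.
\end{proposition}

\begin{proof}
Every point is within $r/p$ of a grid point with the same sites. For $c\in[Q]$, let
\[
f_c(u)=\min\Big(1,\ \min_{u_0}\big(\|u-u_0\|+\dist(u_0,I_c)\big)\Big),
\]
where $u_0$ ranges over grid points with the same sites as $u$. This function is 1-Lipschitz for fixed sites, and it equals $\min(1,\dist(\cdot,I_c))$ on grid points. Rounding to the grid gives $|f_c(u)-f_c(u')|\le\|u-u'\|+4r/p$ for comparable sites.

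If $u$ rounds to $u_0\in I_c$, then $f_c(u)\le r/p$. Since $I_c$ is independent, $\dist(u_0+\frac12,I_c)>\gamma$, and so $f_c(u+\frac12)\ge\gamma-r/p$. By \eqref{eq:jstar}, the vector
\[
\Big(\int f_c(u+\theta)\ee(-j\theta)\,d\theta\Big)_{c\in[Q],\,j\in[j_*]}\in\CC^r
\]
has length at least $c_*$. Let $F(u)$ be its normalization. The bounds for $f_c$ pass to $F$ with a factor $2\sqrt r/c_*\le r$.
\end{proof}

\subsection{Lifting to a long code}

Fix edges $e_i=(x_i,y_i)$ for $i\in[r]$. Let $\omega$ consist of real tables $\omega_i^y,\omega_i^e,\omega_i^x$ for $y_i,e_i,x_i$, with independent entries uniform in $[0,1)$. Put $b(t)=\min(1,3-3t)$. For $t\in[0,1]^r$, let $u_t(\omega)$ be the point whose $i$th table is
\[
b(t_i)\,\omega_i^y+b(t_i)b(1-t_i)\,\omega_i^e+b(1-t_i)\,\omega_i^x\pmod 1 .
\]
Its $i$th site is $y_i$ if $t_i=0$, is $x_i$ if $t_i=1$, and is $e_i$ otherwise. Define
\[
\Phi_t(\omega)=\E_g\,F(u_t(\omega+g)),
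\]
where all entries of $g$ are independent Gaussians of variance $1/(A_0p)$. For each of the $3r$ noise tables, every phase $g[a]$ has variance $1/A_0$. So $\E\max_a|g[a]|\le\sqrt{6/T}$, and hence
\begin{equation}\label{eq:near-sphere}
1-\eta\le|\Phi_t|\le1 .
\end{equation}

Declare $\omega_i^y$ active if $t_i<1/2$, and $\omega_i^x$ active otherwise. Active tables appear with coefficient $1$. Thus each of the $2r$ real coordinates of $\Phi_t$ has the form $\sS_{A_0}h$, where $h$ is legal, $|h|\le1$, and $h$ is $r$-Lipschitz in the supremum norm of each active row.

Let $v\in(\T^\cA)^r$ be uniform. If $\omega_i^y$ is active, put $\tilde v_i=v_i$. Otherwise, put $\tilde v_i(\alpha)=v_i(\beta)$ when $\alpha$ has an $e_i$-partner $\beta$, and $\tilde v_i(\alpha)=0$ when it has none. The \emph{lift} of a function $f$ is $f^\sharp(\omega,v)=(U_{\tilde v}f)(\omega)$, a trigonometric polynomial in $v$. Let $\sN$ average over independent Gaussian noise of variance $\sigma^2$ in each coordinate of $v$. Our long code table is
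\[
\Psi_t=\sN\clip\Phi_t^\sharp .
\]
In the rest of this subsection and the next, $\Phi$ is any real coordinate of $\Phi_t$, and $\Psi$ is the corresponding coordinate of $\Psi_t$. Norms and probabilities are over $(\omega,v)$. By Lemma~\ref{lem:twist}(c), $\clip\Phi^\sharp\approx\Phi^\sharp$. Gaussian integration by parts and Bessel's inequality give the pointwise bounds
\begin{equation}\label{eq:derivatives}
|\Psi|\le2,\qquad|\nabla_v\Psi|\le2/\sigma,\qquad\|\nabla_v^2\Psi\|_{\mathrm{Frobenius}}\le3/\sigma^2 .
\end{equation}

\begin{lemma}\label{lem:nonzero}
With probability $1-O(r2^{-r^2})$, we have $1/2\le|\Psi_t|\le2$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:twist}(c) to $|\Phi_t|^2-1$, and Lemma~\ref{lem:twist}(a) to the square of each coordinate. By \eqref{eq:near-sphere}, $|\Phi_t^\sharp|^2$ is within $5\eta$ of $1$, except with negligible probability. So it suffices to show that
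\begin{equation}\label{eq:smooth}
\Pr[\,|\Psi-\Phi^\sharp|>\eta\,]\le2^{1-r^2}.
\end{equation}

Let $U=U_{\tilde g}$ be the random twist given by the noise $g$ of $\sN$. Let $\bar U=\E U$, a self-adjoint operator with $\sN\Phi^\sharp=(\bar U\Phi)^\sharp$. Write $\Phi=\sS_{2A_0}\Phi'$ with $\Phi'=\sS_{2A_0}h$, and define
\[
W=\sS_{2A_0}(\Phi'-\clip\bar U\Phi')\in\cF(2A_0).
\]
Then $|W|\le3$, and $W\approx\Phi-\bar U\Phi$ by Lemma~\ref{lem:twist}(c).

For a sign vector $z$ on a single active row, let $\partial_z$ be the derivative in direction $z$. The operator $\partial_z\sS_{2A_0}$ has norm $p^{O(1)}$ on $L^2$, so $\partial_zW\approx\partial_z\Phi-\bar U\partial_z\Phi$. Since $\partial_z\Phi\in\cF(A_0)$ is bounded by $r$, we get $|\partial_zW|\preceq3r$.

Let $k=r^2$ and $M=\|W\|_{2k}$. We claim that $M<\eta/4$. Suppose not, so that negligible terms are much smaller than $M^{2k}$. The multiplier of $U$ at a legal $\chi$ has mean squared distance $O(\sigma\en(\chi))$ from $1$. This follows from Proposition~\ref{prop:represent}(a) if $2\en(\chi)\le B$, and from $\sigma B\ge1$ otherwise. Thus, for $j\in\{k-1,k\}$,
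\[
\E_U\|U(W^j)-W^j\|_2^2\le O(\sigma)\sum_{i=1}^r\E_{s,z}\|\partial_z(W^j)\|_2^2\le O(\sigma r^3k^2)M^{2j-2}=O(r^{-13})M^{2j-2},
\]
where $z$ is a random sign vector on a random row $s$ of the $i$th active table. Apply Lemma~\ref{lem:twist}(a) to $W^k\cdot W^{k-1}$ and use Cauchy--Schwarz. This gives
\[
\E_U\|U(W^{2k-1})-W^{2k-1}\|_1\le O(r^{-13/2})M^{2k-2}.
\]
On the other hand, up to a negligible error,
\[
M^{2k}=\langle W^{2k-1},\Phi-\bar U\Phi\rangle=\langle W^{2k-1}-\bar U(W^{2k-1}),\Phi\rangle .
\]
Since $|\Phi|\le1$, we get $M^2=O(r^{-13/2})$, contradicting $M\ge\eta/4$. This proves the claim.

By Lemma~\ref{lem:twist}(b), $\Pr[\,|W^\sharp|>\eta/2\,]\le2^{-k}+2^{-A^2}$. Since $\Phi^\sharp-\Psi\approx W^\sharp$, we obtain \eqref{eq:smooth}.
\end{proof}

\begin{lemma}\label{lem:tstep}
If $t$ and $t'$ differ by $p^{-2}$ in a single coordinate $i$, then $|\Psi_t-\Psi_{t'}|\le r^{-2}$, except with negligible probability.
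\end{lemma}

\begin{proof}
Suppose first that the same tables are active at $t$ and $t'$. The three coefficients defining $u_t$ are 3-Lipschitz, and the real phases of the tables in $\omega$ lie in $[0,p]$. Proposition~\ref{prop:sphere} gives $|\Phi_t-\Phi_{t'}|=O(r^2/p)\le\eta$. By Lemma~\ref{lem:twist}(c), every real coordinate of $\Psi_t-\Psi_{t'}$ has absolute value $\preceq2\eta$, which suffices.

Otherwise, $t_i$ and $t_i'$ lie on opposite sides of $1/2$. Then all three coefficients equal $1$, so $\Phi_t=\Phi_{t'}$. This function depends on $\omega_i^y,\omega_i^e,\omega_i^x$ only through the phase function of their sum. Each of its frequencies in these tables therefore consists of a legal $\chi^e$ and its restrictions $\chi^y,\chi^x$. The noise on $\omega_i^e$ leaves negligible Fourier mass on frequencies with $2\en(\chi^e)>B$. On all other frequencies, the two lifts have the same multiplier by Proposition~\ref{prop:partner}(b). Hence $\Psi_t\approx\Psi_{t'}$.
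\end{proof}

\subsection{A junta lemma}

For $S\subseteq\cA$, let $\one_{i,S}$ be the indicator vector of $S$ in the $i$th block of $v$, and let $\partial_{i,S}$ be the derivative in that direction. We first transfer the Lipschitz property of rows to the long code.

\begin{proposition}\label{prop:hash}
Suppose that $\omega_i^y$ is active. There is a random partition $\cA=\cA_1\cup\dots\cup\cA_m$ under which any two distinct atoms share a part with probability at most $2/m$. For each outcome there is a function $\tilde\Psi$, smooth in $v$, with
\[
|\tilde\Psi|\le2,\qquad|\Psi-\tilde\Psi|\preceq1/m,\qquad\textstyle\sum_j|\partial_{i,\cA_j}\tilde\Psi|\preceq2r .
\]
\end{proposition}

\begin{proof}
Choose a uniform $s\in\F_p$ and a map $o:\overline\F_p\to[m]$ with independent uniform values. Put $\cA_j=\{\alpha:o(\alpha(s))=j\}$. The collision bound follows from \eqref{eq:collide}.

Obtain $\tilde\Phi\in\cF(A_0)$ from $\Phi$ by averaging over further Gaussian noise, of variance $m^{-4}$, on row $s$ of $\omega_i^y$. Then $|\Phi-\tilde\Phi|\le rm^{-2}\sqrt{2\ln(2p)}\le1/(2m)$. By Lemma~\ref{lem:twist}(c), $|\Phi^\sharp-\tilde\Phi^\sharp|\preceq1/m$.

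Given signs $\eps_1,\dots,\eps_m$, let $z(w)=\eps_{o(w)}$ on this row. We claim that
\[
\textstyle\sum_j\eps_j\partial_{i,\cA_j}\tilde\Phi^\sharp\approx(\partial_z\tilde\Phi)^\sharp .
\]
By Proposition~\ref{prop:represent}(b), the two sides have the same multiplier when $\|\chi_{i,s}\|_1\le B$. At other frequencies, the multipliers differ by $O(\|\chi_{i,s}\|_1)$. There the added noise contributes a factor of at most $\exp(-m^{-4}\|\chi_{i,s}\|_1)$, and the product is negligible. This proves the claim.

By Lemma~\ref{lem:twist}(c), $|(\partial_z\tilde\Phi)^\sharp|\preceq2r$. There are only $2^m\le2^A$ choices of signs, so $\sum_j|\partial_{i,\cA_j}\tilde\Phi^\sharp|\preceq2r$. Take $\tilde\Psi=\sN\clip\tilde\Phi^\sharp$.
\end{proof}

Given $\omega$, call an atom $\alpha$ \emph{heavy} for $\Psi$ in block $i$ if $\E_v|\partial_{i,\{\alpha\}}\Psi(\omega,v)|^2>\tau$, and \emph{light} otherwise. By \eqref{eq:derivatives}, at most $4/(\sigma^2\tau)$ atoms are heavy. The next proof combines Herbst's exponential moment method with Friedgut's hypercontractivity argument~\cite{Fri}.

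\begin{lemma}[Junta Lemma]\label{lem:junta}
Let the shift $u=u(\omega)\in(\T^\cA)^r$ satisfy one of the following.
\begin{itemize}
\item[(a)] Every coordinate of $u$ is within $p^{-2}$ of $0$.
\item[(b)] For some fixed $i$ with $\omega_i^y$ active, $u$ is supported on the light atoms in block $i$.
\end{itemize}
Then $\Pr[\,|\Psi(\omega,v+u)-\Psi(\omega,v)|>\eta\,]\le2^{1-r^2}$.
\end{lemma}

\begin{proof}
Let $W=\Psi(\omega,v+u)-\Psi(\omega,v)$, $\kappa_0=2r^5$, and $\lambda=r^{20}$. For $|\kappa|\le\kappa_0$, put
\[
V=\exp(\kappa W/2),\qquad V_\lambda=\exp((\kappa/2+\mathrm i\lambda)W),\qquad Z=Z(\kappa)=\|V\|_2^2=\|V_\lambda\|_2^2 .
\]
Since $Z\ge\exp(-4\kappa_0)$, negligible terms are much smaller than $Z$. Expand $V$ in the variable $v$. Its \emph{spectral sample} is the random pair $(\omega,\nu)$ with density $|\hat V(\omega,\nu)|^2/Z$. We write $\E_V$ and $\Pr_V$ for this distribution, and likewise for $V_\lambda$. By Parseval's identity and \eqref{eq:derivatives},
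\begin{equation}\label{eq:spectral}
\E_V\|\nu\|_1\le\E_V\|\nu\|_2^2\le r^{50},\qquad\E_{V_\lambda}\|\nu\|_2^4=O(\lambda^4/\sigma^4)=O(m).
\end{equation}

It suffices to prove, for all $|\kappa|\le\kappa_0$, that
\begin{equation}\label{eq:goal}
\E_V|\ee(\langle\nu,u\rangle)-1|^2\le\eta^2/64 .
\end{equation}
Indeed, a change of variables and Cauchy--Schwarz then give
\[
|Z'(\kappa)|=\big|\E[\Psi(v)(V^2(v-u)-V^2(v))]\big|\le4\|V(\cdot-u)-V\|_2\|V\|_2\le\eta Z/2 .
\]
So $Z(\pm\kappa_0)\le\exp(\kappa_0\eta/2)$, and Markov's inequality proves the lemma.

In case (a), the left side of \eqref{eq:goal} is at most $4\pi p^{-2}\E_V\|\nu\|_1$, which is small enough. In case (b), let $\cL=\cL(\omega)$ be the set of light atoms in block $i$. We will show that $\Pr_V[\supp\nu_i\cap\cL\neq\emptyset]=O(r^{-9})$, which implies \eqref{eq:goal}.

For $S\subseteq\cA$ and $\theta$ uniform in $[-\frac12,\frac12]$, write $\Delta_Sf=f(\omega,v+\theta\one_{i,S})-f(\omega,v)$, and abbreviate $\Delta_\alpha=\Delta_{\{\alpha\}}$. Norms now include the average over $\theta$. Thus $\|\Delta_SV\|_2^2=2Z\Pr_V[\nu_i(S)\ne0]$, and likewise for $V_\lambda$.

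\emph{The spectral sample of $V_\lambda$ has small support.} Fix a partition and a function $\tilde\Psi$ from Proposition~\ref{prop:hash}. Let $f=|V_\lambda|V_\lambda=\exp((\kappa+\mathrm i\lambda)W)$, and define $\tilde f$ in the same way from $\tilde\Psi$. That proposition gives
\[
\|f-\tilde f\|_1=O(\lambda Z/m)\qquad\text{and}\qquad\textstyle\sum_j\|\partial_{i,\cA_j}\tilde f\|_1=O(\lambda rZ).
\]
All complex numbers satisfy $|z-z'|^2\le2\big||z|z-|z'|z'\big|$. Therefore
\[
\sum_j\|\Delta_{\cA_j}V_\lambda\|_2^2\le2\sum_j\|\Delta_{\cA_j}f\|_1\le4m\|f-\tilde f\|_1+2\sum_j\|\partial_{i,\cA_j}\tilde f\|_1=O(\lambda rZ).
\]
Averaged over the partition, the number of parts with $\nu_i(\cA_j)\ne0$ is at least $|\supp\nu_i|-2|\supp\nu_i|^2/m$. With \eqref{eq:spectral}, this gives $\E_{V_\lambda}|\supp\nu_i|=O(\lambda r)$. Equivalently,
\begin{equation}\label{eq:linear}
\textstyle\sum_\alpha\|\Delta_\alpha V_\lambda\|_2^2=O(\lambda rZ).
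\end{equation}
The important point is that this bound is linear in $\lambda$.

\emph{Small jumps.} Write $\one[\alpha\in\cL]\,\Delta_\alpha V=f_\alpha+g_\alpha$, where $f_\alpha$ is the part on which $|\Delta_\alpha W|\le1/\lambda$. On that part,
\[
|\Delta_\alpha V|\le\kappa_0V|\Delta_\alpha W|\qquad\text{and}\qquad|\Delta_\alpha V_\lambda|\ge V|\sin(\lambda\Delta_\alpha W)|\ge\tfrac\lambda2V|\Delta_\alpha W| .
\]
By \eqref{eq:linear}, $\sum_\alpha\|f_\alpha\|_2^2=O(\kappa_0^2rZ/\lambda)=O(r^{-9}Z)$.

\emph{Large jumps.} Fix $\omega$ and $\theta$. If $\alpha$ is light, then $\E_v|\Delta_\alpha W|^2\le4\tau$. So $g_\alpha$ is supported on a set of $v$ of measure at most $4\lambda^2\tau$. Let $d=r^{60}$ and $\rho=1-1/d$. In the variable $v$, \eqref{eq:hyper} and H\"older's inequality give
\[
\|\sP_\rho g_\alpha\|_2\le\|g_\alpha\|_{1+\rho^2}\le(4\lambda^2\tau)^{1/(4d)}\|g_\alpha\|_2\le2^{-r}\|g_\alpha\|_2 .
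\]
Now average over $\omega$ and $\theta$. Since $\sum_\alpha\|g_\alpha\|_2^2\le2r^{50}Z$ by \eqref{eq:spectral}, we get $\sum_\alpha\|\sP_\rho g_\alpha\|_2^2=O(r^{-9}Z)$.

Combining the two kinds of jumps,
\[
2Z\,\E_V\big[|\supp\nu_i\cap\cL|\,\rho^{2\|\nu\|_1}\big]=\sum_\alpha\|\sP_\rho(f_\alpha+g_\alpha)\|_2^2=O(r^{-9}Z).
\]
We have $\rho^{2\|\nu\|_1}\ge1/16$ unless $\|\nu\|_1>d$, and that event has probability at most $r^{-10}$ by \eqref{eq:spectral}. Hence $\Pr_V[\supp\nu_i\cap\cL\ne\emptyset]=O(r^{-9})$, as needed.
\end{proof}

\subsection{Finishing the proof}

Now let $e_1,\dots,e_r$ be independent uniform edges, independent of $(\omega,v)$. Let $J_i$ be the set of atoms that are heavy in block $i$ for some real coordinate of some $\Psi_t$, where $t$ ranges over the $p^{-2}$-grid on the face $t_i=0$. Then
\[
|J_i|\le p^{O(r)}/(\sigma^2\tau)\le2^{r^{131}} .
\]
On this face, the $i$th site is $y_i$ and the $i$th table is $\omega_i^y$. So $J_i$ is determined by $y_i$, $\omega_i^y$, and $(e_j,\omega_j)_{j\ne i}$. The next lemma is the only place where we use that the formula is unsatisfiable.

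\begin{lemma}\label{lem:decode}
If $t_i=1$, then $\E|\Psi_t(\omega,v+\theta\one_{i,J_i})-\Psi_t(\omega,v)|^2\le2^{-\Omega(T)}$ for every $\theta\in\T$.
\end{lemma}

\begin{proof}
Let $\mathcal R=(\omega_i^y,(e_j,\omega_j,v_j)_{j\ne i})$, which is independent of $e_i$. Apply to $\Phi_t$ the twists in all blocks $j\ne i$, and then fix $\mathcal R$. What remains is a $\CC^r$-valued function $f$ of the table $\omega_i^x$. Since $t_i=1$, this function is determined by $x_i$ and $\mathcal R$.

Let $M_0=\sum_\chi|\hat f(\chi)|^2$, so that $\E M_0\le1$. Let $M_1$ be the part of this sum coming from frequencies of finite weight for which some atom in $\supp\nu(\chi)$ has its $e_i$-partner in $J_i$.

Given $\mathcal R$, label the Label Cover instance at random as follows. At a left vertex $x_i$, sample $\chi$ with probability $|\hat f(\chi)|^2/M_0$, pick a uniform $\alpha\in\supp\nu(\chi)$, and use the label $(\alpha(j))_{j\in[T]}$. At a right vertex $y_i$, pick a uniform $\beta\in J_i$ and use the label $(\beta(j))_{j\in[T]}$. Use an arbitrary label whenever a step is undefined or the result is not a label. By Proposition~\ref{prop:partner}(a), the edge $e_i$ is satisfied with probability at least $\E[M_1/M_0]/(B\,2^{r^{131}})$, where $0/0=0$. Since $T=r^{200}$, Theorem~\ref{thm:lc} gives $\E[M_1/M_0]\le2^{-\Omega(T)}$.

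The shift by $\theta\one_{i,J_i}$ changes only the multipliers of frequencies counted in $M_1$. So, given $e_i$ and $\mathcal R$, the mean squared change in $\clip\Phi_t^\sharp$ is at most $\min(4M_1,32r)\le\sqrt{128rM_1}$. By Cauchy--Schwarz,
\[
\E\sqrt{M_1}\le\sqrt{\E[M_1/M_0]\,\E M_0}\le2^{-\Omega(T)}.
\]
Finally, $\sN$ is a contraction on $L^2$ and commutes with the shift.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
For $(t,\phi)\in\mathbb G$, define
\[
\Theta(t,\phi)=\Psi_t\Big(\omega,\ v+\sum_{i=1}^r\phi_i\one_{i,J_i}\Big).
\]
The sets $J_i$ do not depend on $v$. So, given the edges and $\omega$, the second argument is uniform for each fixed $\phi$. We check that each individual condition in Proposition~\ref{prop:topology} fails with probability $O(r2^{-r^2})$. An error of $\eta$ in each real coordinate gives a total error of $\sqrt{2r}\,\eta<r^{-2}/2$.

Condition (i) is Lemma~\ref{lem:nonzero}. Condition (ii) is Lemma~\ref{lem:tstep} for steps in $t$, and Lemma~\ref{lem:junta}(a) for steps in $\phi$. Condition (iv) follows from Lemma~\ref{lem:decode} and Markov's inequality.

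For condition (iii), let $t_i=0$. Adding $\theta$ to a whole row of $\omega_i^y$ multiplies $\Phi_t$ by $R_\theta$. Thus every frequency of the $l$th complex coordinate of $\Phi_t$ has row sums $j_l$ in this table. If the frequency has finite weight, then $\nu_i(\cA)\equiv j_l\pmod p$, and so $\nu_i(\cA)=j_l$. It follows that $\Phi_t^\sharp(\omega,v+\theta\one_{i,\cA})=R_\theta\Phi_t^\sharp(\omega,v)$. Since clipping has negligible effect,
\[
\Psi_t(\omega,v+\theta\one_{i,J_i})\approx R_\theta\Psi_t(\omega,v-\theta\one_{i,\cA\setminus J_i}).
\]
The atoms outside $J_i$ are light for every coordinate of $\Psi_t$, so Lemma~\ref{lem:junta}(b) gives (iii).

There are $p^{O(r)}=2^{O(r\log r)}$ conditions in all. By a union bound, some choice of the edges, $\omega$, and $v$ satisfies every one of them. This contradicts Proposition~\ref{prop:topology}.
\end{proof}

\section{Conclusions and Open Questions}\label{sec:conclusion}

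Assuming $\mathsf{NP}\not\subseteq\mathsf{QP}$, we have shown that efficient algorithms need $(\log n)^{\Omega(1)}$ colors on 3-colorable graphs. We close with three directions that our proof does not reach.

\paragraph{More colors}
The topological argument uses at least one Label Cover edge per color, so it cannot go beyond $\log n$ colors. Much stronger bounds are known for hypergraphs~\cite{KS}.

\begin{question}
Is it quasi-\textsf{NP}-hard to color 3-colorable graphs with $2^{(\log n)^{\Omega(1)}}$ colors?
\end{question}

\paragraph{Independent sets}
Proposition~\ref{prop:sphere} uses that every vertex receives a color. It gives no bound on the size of a single independent set.

\begin{question}
Is it quasi-\textsf{NP}-hard to find an independent set of size $n/(\log n)^c$ in a 3-colorable graph, for some $c>0$?
\end{question}

\paragraph{Polynomial time reductions}
The short code contributes a factor $2^{\operatorname{poly}(Q)}$ to the size of $H$. This factor is polynomial in $N$ when $Q$ is a small power of $\log N$. The superpolynomial cost comes only from listing $\operatorname{poly}(Q)$ independent clauses in each vertex.

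\begin{question}
Can the choice of clauses be derandomized, so that $(\log n)^{\Omega(1)}$ colors are necessary assuming only $\mathsf P\ne\mathsf{NP}$?
\end{question}

\end{document}
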